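\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Sh}{\mathsf{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ket}[1]{|#1\rangle}
\DeclareMathOperator{\jet}{jet}
\DeclareMathOperator{\wt}{wt}

\title{Hermitian Codes at Capacity and Decoded Quantum Interferometry}
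\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Decoded Quantum Interferometry (DQI) converts a decoder that corrects a fraction $\tau$ of errors into an optimizer whose performance is given by a semicircle law $\Phi(\tau)$. Gu and Jordan applied it to Hermitian Optimal Polynomial Intersection (HOPI) and obtained $\Phi(R/2)$ at rate $R$. Here, we give a polynomial-time quantum algorithm that achieves $\Phi(R)-\delta$, for any fixed $\delta>0$, on every instance and in every characteristic. For balanced constraints at rate $0.2$, this raises the asymptotic satisfaction fraction from $80\%$ to $90\%$. The value $\Phi(R)$ was recently reached for Reed--Solomon codes over prime fields using polynomial bounds on list size, which are known to fail in small characteristic. Our main ingredient is a classical decoder that never forms a list. It corrects random errors in Hermitian codes up to capacity using only linear algebra. Both results also hold for Reed--Solomon codes over all fields of polynomial size, including binary extension fields.
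\end{abstract}

\section{Introduction}

Few optimization problems admit quantum algorithms whose proven approximation guarantees exceed those of all known efficient classical methods. Decoded Quantum Interferometry (DQI)~\cite{dqi} supplies some of the clearest examples. It finds a codeword satisfying many local constraints by coherently decoding the dual code, and the quality of its output grows with the number of errors that the decoder corrects. For Reed--Solomon codes the resulting problem is called Optimal Polynomial Intersection (OPI).

Gu and Jordan~\cite{gj} carried this approach to Hermitian codes, which have length $q^3$ over a field of only $q^2$ elements. Their algorithm for Hermitian Optimal Polynomial Intersection (HOPI) decodes up to half the dual distance, an error fraction of about $R/2$ at rate $R$. They asked whether decoding further would improve the result, and whether Hermitian codes can be decoded efficiently near the information-theoretic limit, an error fraction of $R$.

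For Reed--Solomon codes over prime fields, both questions have since been answered through list decoding up to capacity~\cite{bcpzz,sw2}. That decoder interpolates a differential equation and enumerates its solutions, which requires the characteristic to exceed the degree of the message. Hermitian codes lie far outside this regime: the characteristic is at most $q$, while the degree is of order $q^3$. Small characteristic is a real obstruction, because Reed--Solomon codes over such fields can have superpolynomial lists just beyond the Johnson radius~\cite{agg,zhu}.

In this work, we answer both questions for all Hermitian codes, the second in the setting of random errors. We use the interpolation step of~\cite{bcpzz}, but we do not solve the differential equation. We show instead that the span of all the interpolants is, with overwhelming probability, \emph{the same for two independent samples of the noise}. Adding a codeword translates this span, so the decoder can simulate the noise itself and solve for the translation. We then show that discarding a small random set of constraints removes almost all interference between errors with the same syndrome. Together these facts double the radius in the semicircle law on every HOPI instance.

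\section{Related Work}

DQI belongs to a family of algorithms derived from Regev's reduction~\cite{regev}. Chailloux and Tillich~\cite{ct} and Chailloux~\cite{ch} improved its performance on randomly shifted OPI instances using soft decoders. For worst-case OPI, Sun and Wootters~\cite{sw1} showed that solutions beyond the original semicircle law exist, and Horinaga and Yamakawa~\cite{hy} and Jo~\cite{jo} gave algorithms that find such solutions. The closest result to ours is the later theorem of Sun and Wootters~\cite{sw2}, which reaches the semicircle law at radius $R$ for worst-case OPI over prime fields. Other curves are considered in~\cite{ms} and other variants of OPI in~\cite{rs}. For Hermitian codes, the Guruswami--Sudan algorithm~\cite{gs} decodes the dual up to the Johnson radius $1-\sqrt{1-R}$. We know of no earlier guarantee for general HOPI instances, or for random ones, that exceeds the semicircle law at this radius.

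Within coding theory, interpolation with hidden derivatives up to capacity is due to Brakensiek, Chen, Putterman, Zhang and Zheng~\cite{bcpzz}; see also~\cite{jer}. Our Lemma~\ref{lem:interp} is their argument, in the weighted-simplex form presented by Harsha, Kumar and Saptharishi~\cite{hks}, transferred to the Hermitian curve. The main new steps are the rigidity of the interpolation space (Lemma~\ref{lem:rigid}), a bound on agreement patterns valid in every characteristic (Lemma~\ref{lem:patterns}), and their use in decoding and in DQI.

Several older ideas enter these steps. Rigidity is an elementary analogue of the stability of a Harder--Narasimhan filtration~\cite{hn} across a large gap in slopes. The pattern bound uses the power-series recursion of Kopparty~\cite{kop} and the linear-independence argument of R\'onyai, Babai and Ganapathy~\cite{rbg}. Separating large from small Fourier coefficients, and handling the large ones by list recovery of the dual code, is familiar from leakage-resilient secret sharing~\cite{mpsw,sw2}.

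\section{Background}

\subsection{Notation}

\begin{center}
\begin{tabular}{ll}
\toprule
\textbf{Symbol} & \textbf{Description}\\
\midrule
$\F$, $p$ & The field $\F_{q^2}$ and its characteristic\\
$n$, $g$ & Block length $q^3$ and genus $q(q-1)/2$\\
$\cL_t$, $\cC_t$ & Functions of pole order at most $t$, and their evaluation code\\
$k$, $R$ & Dimension of $\cC_t$ and rate $k/n$\\
$t'$ & Parameter of the dual code\\
$\cD_J$ & Words of $\cC_{t'}$ that vanish on $J\subseteq[n]$\\
\midrule
$F_i$, $\rho$ & Constraint sets and their density $|F_i|/q^2$\\
$\langle s\rangle$ & Mean number of constraints satisfied by the output\\
\bottomrule
\end{tabular}
\end{center}

\subsection{Decoded Quantum Interferometry}

We use DQI with independent errors, as in~\cite{ct,ros}. Let the columns of $B$ be a basis of a code in $\F^n$, and let $\chi$ be a nontrivial additive character of $\F$. For each coordinate choose a function $\psi_i(z)=\sum_u a_i(u)\chi(uz)$ with $\sum_u|a_i(u)|^2=1$, and put $a(e)=\prod_i a_i(e_i)$. The algorithm prepares $\sum_e a(e)\ket{e}\ket{B^Te}$, erases $e$ with a syndrome decoder, applies a Fourier transform, and measures. The decoder thus faces independent errors with laws $\mu_i(u)=|a_i(u)|^2$.

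For constraint sets $F_i$ of density $\rho\in(0,1)$, the standard choice is
\begin{equation}\label{eq:local}
\psi_i^\tau=\sqrt{1-\tau}+\sqrt{\tau}\,\frac{\mathbf 1_{F_i}-\rho}{\sqrt{\rho(1-\rho)}} .
\end{equation}
It has $\mu_i(0)=1-\tau$. For $\tau\le1-\rho$, the average of $\mathbf 1_{F_i}|\psi_i^\tau|^2$ over $\F$ is the semicircle law
\begin{equation}
\Phi_\rho(\tau)=\Big(\sqrt{\tau(1-\rho)}+\sqrt{\rho(1-\tau)}\Big)^2 .
\end{equation}
We set $\Phi_\rho(\tau)=1$ for $\tau>1-\rho$.

\subsection{Hermitian Codes}

The curve $y^q+y=x^{q+1}$ has $n=q^3$ affine points $P_1,\dots,P_n$ over $\F$ and one point $P_\infty$ at infinity. Let $\cO$ be its affine coordinate ring and $K$ its function field. We write $\deg f$ for the pole order of $f$ at $P_\infty$, so that $\deg x=q$ and $\deg y=q+1$. Then
\[
\cL_t=\{f\in\cO:\deg f\le t\},\qquad \cC_t=\{(f(P_1),\dots,f(P_n)):f\in\cL_t\}.
\]
We use the following standard facts~\cite{sti}. The space $\cL_t$ is spanned by the monomials it contains, and $t+1-g\le\dim\cL_t\le t+1$. Every integer that is at least $2g$ is the degree of an element of $\cO$. A nonzero $f\in\cO$ has at most $\deg f$ zeros, counted with multiplicity over the algebraic closure, so $\cC_t$ has distance at least $n-t$. Finally,
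\[
\cC_t^\perp=\cC_{t'},\qquad t'=n+2g-2-t .
\]
Since $g=o(n)$, we have $t'/n=1-R+o(1)$.

\subsection{Hermitian Optimal Polynomial Intersection}

An instance of HOPI consists of a prime power $q$, an integer $0\le t<n$, and explicitly listed sets $F_1,\dots,F_n\subseteq\F$ of density $\rho$. The task is to find $f\in\cL_t$ such that $f(P_i)\in F_i$ for as many $i$ as possible. The main theorem of~\cite{gj} gives $\langle s\rangle/n=\Phi_\rho(R/2)-o(1)$.

\section{Results}

Our main result replaces $R/2$ by $R$, with no assumption on the field or on the structure of the constraint sets.

\begin{theorem}[HOPI at the full dual distance]\label{thm:main}
For every $\delta>0$ there is a quantum algorithm that, on every HOPI instance of rate $R$ and density $\rho$, outputs $f\in\cL_t$ with
\[
\frac{\langle s\rangle}{n}\ \ge\ \Phi_\rho(R)-\delta .
\]
Its running time is at most $C(\delta)\,n^{c}$, where $c$ is an absolute constant.
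\end{theorem}

Keeping the best of $O(n/\delta)$ runs gives a fraction $\Phi_\rho(R)-2\delta$ with probability $1-2^{-n}$. For small $\delta$, the theorem improves on~\cite{gj} at every fixed $R,\rho\in(0,1)$ for which the earlier guarantee is below $1$. Table~\ref{tab} compares the two in the balanced case, alongside the value $\rho+(1-\rho)R$ of Prange's classical algorithm~\cite{prange}. Nearly all constraints can now be satisfied at rate $1/2$. Unique decoding needs rate $1$ for this, and the Johnson radius needs rate $3/4$.

\begin{table}[ht]
\centering
\begin{tabular}{ccccc}
\toprule
$R$ & Prange & Gu--Jordan & Johnson radius & Theorem~\ref{thm:main}\\
\midrule
0.1 & 0.550 & 0.718 & 0.721 & \textbf{0.800}\\
0.2 & 0.600 & 0.800 & 0.807 & \textbf{0.900}\\
0.3 & 0.650 & 0.857 & 0.870 & \textbf{0.958}\\
0.5 & 0.750 & 0.933 & 0.955 & \textbf{1.000}\\
\bottomrule
\end{tabular}
\caption{Limiting satisfaction fractions at $\rho=1/2$, evaluated from the closed formulas. The fourth column is the benchmark $\Phi_\rho(1-\sqrt{1-R})$.}\label{tab}
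\end{table}

The algorithm rests on a classical decoding theorem. Arbitrary constraint sets produce noise that can be far from uniform, so we need the following class of distributions.

\begin{definition}[Split noise]
A product distribution $\mu=\mu_1\times\dots\times\mu_n$ on $\F^n$ is \emph{$(L,\eta)$-split} if there are sets $A_i\ni0$ with $|A_i|\le L$ such that $\mu_i(u)\le\eta$ for all $u\notin A_i$.
\end{definition}

An \emph{$\eps$-random} set $J\subseteq[n]$ contains each index independently with probability $\eps$.

\begin{theorem}[Decoding at capacity]\label{thm:decode}
For all $\eps>0$ and $L\ge1$ there are $\eta>0$ and randomized classical decoders, running in time $C(\eps,L)\,n^{c}$ with $c$ absolute, such that the following hold whenever $t'+\tau n\le(1-\eps)n$.
\begin{enumerate}
\item[(a)] Suppose each $e_i$ is independently zero with probability $1-\tau$ and otherwise uniform in $\F\setminus\{0\}$. Then any word of $\cC_{t'}$ is recovered from its sum with $e$ with probability $1-e^{-\Omega(n)}$.
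\item[(b)] Suppose $e\sim\mu$, where $\mu$ is $(L,\eta)$-split and $\mu_i(0)\ge1-\tau$ for all $i$. Let $J$ be $\eps$-random, and give the decoder $\mu$ and $J$. With probability $1-e^{-\Omega(n)}$ over $J$, $e$ and the decoder's coins, every word of $\cD_J$ is recovered from its sum with $e$.
\end{enumerate}
\end{theorem}

The code $\cC_{t'}$ has rate $t'/n+o(1)$, and the channel in part (a) has capacity $1-\tau-o(1)$. Hermitian codes therefore achieve the capacity of the symmetric channel under polynomial-time decoding.

The proofs, given in the appendices, have three steps. First, we attach to each word $z$ a $K$-vector space $U(z)$ of differential polynomials. Changing one symbol moves the degrees of its generators only slightly, so at a gap in those degrees the space does not change at all. A hybrid argument then gives $U(e)=U(e')$ for independent samples of the noise. This determines the codeword up to the group $\Gamma$ of translations that preserve $U(e)$.

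Second, we control $\Gamma$. For symmetric noise it can be made trivial. In general it cannot, since noise that is uniform on $\F_2$ hides every binary codeword. We show that the words of $\Gamma$ have so few distinct supports that a random $J$ meets every nonempty one.

Third, we bound interference. Beyond half the distance, distinct errors can share a syndrome, so a high probability of correct decoding does not by itself give a worst-case guarantee. We show that after shortening at $J$, the total amplitude of these collisions is exponentially small. On the primal side, shortening amounts to ignoring the constraints in $J$.

The argument uses little about the curve, and it also applies to the line.

\begin{corollary}[Reed--Solomon codes in every characteristic]\label{cor:rs}
Theorems~\ref{thm:main} and~\ref{thm:decode} hold for OPI and for Reed--Solomon codes on any $n$ distinct points of any finite field $\F$ of size polynomial in $n$, with $|\F|^c$ in place of $n^c$ in the running time.
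\end{corollary}

For such fields, this removes the primality assumption from the approximation guarantee of~\cite{sw2}.

\section{Limits and Open Questions}

Our results are asymptotic. The exponent of $n$ is absolute, but the constants produced by the proof are enormous, and we claim no improvement at small sizes such as $q=5$. It would be useful to know how much of the gain survives with only one or two derivatives.

The radius $R$ is optimal for classical syndrome decoding of the states~\eqref{eq:local}. For uniformly random sets $F_i$ of fixed density, Hoeffding's inequality gives $\mu_i(u)=O(q^{-2}\log q)$ for all $i$ and all $u\ne0$, with high probability. An error of typical weight then has probability at most $q^{-(2\tau-o(1))n}$. Any decoder is correct on at most $q^{2Rn}$ errors, so it fails with probability $1-o(1)$ for fixed $\tau>R$. This argument does not restrict quantum decoders.

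Over prime fields, all constraints of OPI can be satisfied when $R+\rho>1$~\cite{sw2}. That statement is false for HOPI. The dual code contains the all-ones word, so $\sum_if(P_i)=0$ for all $f\in\cL_t$. For even $q$, let $F_1$ consist of the elements of absolute trace $1$, and every other $F_i$ of those of trace $0$. Then some constraint must fail. We do not know how far below $\delta n$ the number of failures can be pushed.

Finally, our proof needs $g=o(n)$, which excludes asymptotically good codes over a fixed alphabet. We also prove no classical lower bound, so the quantum advantage is relative to known algorithms.

\clearpage
\appendix

\section{Interpolation with Derivatives}

Throughout the appendices, $\eps\in(0,1)$ is fixed and $0\le t'\le(1-\eps)n$. We assume that $q$ exceeds a constant depending on the fixed parameters. Asymptotic notation may depend on those parameters and on nothing else. In particular, it is uniform in $p$.

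\subsection{Jets}

At every affine point $P$, the function $T=x-x(P)$ is a local parameter. The Hasse derivative $f\mapsto f^{(j)}$ with respect to $x$ acts on expansions at $P$ by $T^i\mapsto\binom ijT^{i-j}$. For a constant $d$, define
\[
\jet f=\sum_{j=0}^df^{(j)}Z^j\ \in\ K[Z]/(Z^{d+1})\cong K^{d+1}.
\]
This map is a ring homomorphism. For $d<q$, the curve equation gives $\jet x=x+Z$ and $\jet y=y+x^qZ$. Hence, for $f\in\cO$ and $j\le d$, we have $f^{(j)}\in\cO$ and $\deg f^{(j)}\le\deg f+dq^2$.

Put $\gamma=\eps/8$ and $w=t'+\lfloor\gamma n\rfloor$. Call $f$ \emph{short} if $f\in\cL_{t'+dq}$. The jet of a short function has all its entries in $\cL_w$. Since $\sum_j(-1)^j\binom ij=0$ for $i>0$, every $f\in\cO$ satisfies
\begin{equation}\label{eq:taylor}
\sum_{j=0}^d(-T)^jf^{(j)}=f(P)+T^{d+1}E_f\qquad\text{for some }E_f\in\F[[T]]
\end{equation}
at each evaluation point $P$.

\subsection{The Interpolation Space}

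Let $\theta=\gamma/4$. For constants $m$ and $\omega$ chosen below, put $D=\lfloor(1+2\theta)m\rfloor$ and
\begin{align*}
\cM&=\Big\{\beta\in\N^{d+1}:\ \textstyle\sum_{j=0}^d j\beta_j\le\omega m,\ \ |\beta|\le D\Big\},\qquad M=|\cM|,\\
V_N&=\Big\{\textstyle\sum_{\beta\in\cM}a_\beta Y_0^{\beta_0}\cdots Y_d^{\beta_d}:\ a_\beta\in\cL_{N-w|\beta|}\Big\}.
\end{align*}
We say that $Q\in V_N$ \emph{vanishes at} $(P,z)$, where $z\in\F$, if
\begin{equation}\label{eq:vanish}
Q\Big(z-\sum_{j=1}^d(-T)^jY_j+T^{d+1}E,\ Y_1,\dots,Y_d\Big)\equiv0\pmod{T^m}
\end{equation}
in $\F[[T]][E,Y_1,\dots,Y_d]$, with the coefficients of $Q$ expanded at $P$. Let $N_0=\lceil m(w+\gamma n)\rceil$. Two properties hold for every short $f$.

\begin{description}
\item[Shift.] The map $(\Sh_fQ)(Y)=Q(Y-\jet f)$ preserves $V_N$. Moreover, $Q$ vanishes at $(P,z)$ if and only if $\Sh_fQ$ vanishes at $(P,z+f(P))$. This follows from~\eqref{eq:taylor} on substituting $E-E_f$ for $E$ and $Y_j-f^{(j)}$ for $Y_j$.
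\item[Roots.] If $N\le N_0+\gamma n$ and $Q\in V_N$ vanishes at $(P_i,f(P_i))$ for at least $t'+\eps n/2$ indices $i$, then $Q(\jet f)=0$. Indeed, $Q(\jet f)$ lies in $\cL_N$ and has a zero of order at least $m$ at each of these points, while $N/m\le t'+3\gamma n+1<t'+\eps n/2$.
\end{description}

\begin{lemma}[Interpolation, after~\cite{bcpzz,hks}]\label{lem:interp}
For every $L'$ there are constants $d,m,\omega,C_0$ with the following properties. Condition~\eqref{eq:vanish} consists of at most $C_0$ linear equations over $\F$, whose coefficients are polynomials in $z$ of degree at most $D$. For $N\ge N_0$ and any $L'n$ pairs $(P,z)$, some nonzero $Q\in V_N$ vanishes at all of them.
\end{lemma}

\begin{proof}
Let $\Sigma_u=\{c\in\mathbb R_{\ge0}^d:\sum_jjc_j\le u\}$. A term $T^aE^bY_1^{c_1}\cdots Y_d^{c_d}$ in~\eqref{eq:vanish} has $(d+1)b\le a$ and $\sum_jjc_j\le\omega m+a$. Only terms with $a<m$ matter, so we may take
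\[
C_0=m\Big(\frac m{d+1}+1\Big)\,\big|\Sigma_{(\omega+1)m}\cap\N^d\big| .
\]
Each coefficient $a_\beta$ ranges over a space of dimension at least $N-wD-g\ge\theta mn$. Letting $\beta_0$ range over $[0,\theta m]$ gives
\[
\dim V_N\ge\theta^2m^2n\,\big|\{c\in\Sigma_{\omega m}\cap\N^d:|c|\le(1+\theta)m\}\big| .
\]
Put $H_d=\sum_{j=1}^d1/j$ and $\omega=(1+\theta/2)(d+1)/H_d$. A uniform point $c$ of $\Sigma_\omega$ has $\E|c|=\omega H_d/(d+1)=1+\theta/2$. By Markov's inequality, $|c|\le1+\theta$ with probability at least $\theta/4$. Also,
\[
\frac{\operatorname{vol}\Sigma_{\omega+1}}{\operatorname{vol}\Sigma_\omega}=(1+1/\omega)^d\le(ed)^{1/(1+\theta/2)} .
\]
As $m\to\infty$ with $d$ fixed, the lattice-point counts are asymptotic to volumes. The ratio of our bounds on equations and unknowns therefore has limit at most
\[
\frac{4L'(ed)^{1/(1+\theta/2)}}{\theta^3(d+1)} .
\]
Choose $d$ to make this less than $1/2$, and then choose $m$ large.
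\end{proof}

\section{Rigidity of the Interpolation Space}

Fix the constants of Lemma~\ref{lem:interp} and sets $A_i'\subseteq\F$ of size at most $L'$. For $z\in\F^n$, let $W_N(z)$ be the $\F$-space of all $Q\in V_N$ that vanish at $(P_i,z_i-u)$ for every $i$ and every $u\in A_i'$. Let $U_N(z)$ be its $K$-span. This span is nonzero for $N\ge N_0$, and the shift property gives
\begin{equation}\label{eq:cov}
U_N(z+f)=\Sh_fU_N(z)
\end{equation}
for short $f$. Here and below we identify a function with its evaluation vector when combining it with words.

\subsection{Independence from the Noise Sample}

\begin{lemma}[Rigidity]\label{lem:rigid}
There are a constant $\eta>0$, depending only on $\eps$ and $L'$, and a polynomial-time computable level $N(z)\in[N_0,N_0+\gamma n]$ with the following property. Let $z,z'$ be independent random words, each with independent coordinates. Suppose that for all but $\eta n$ indices $i$,
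\[
\max_{u\in\F}\big|\Pr[z_i=u]-\Pr[z_i'=u]\big|\le\eta .
\]
Then $U_{N(z)}(z')=U_{N(z)}(z)$ with probability $1-e^{-\Omega(n)}$.
\end{lemma}

\begin{proof}
Write $\phi_z(N)=\dim_\F W_N(z)$ and $r_z(N)=\dim_KU_N(z)\le M$.

\emph{Step 1: rank is a slope.} We claim that for $N'\ge N+2g$,
\begin{equation}\label{eq:slope}
\phi_z(N)-\phi_z(N-1)\ \le\ r_z(N)\ \le\ \phi_z(N')-\phi_z(N'-1).
\end{equation}
For $Q=\sum a_\beta Y^\beta$ with $a_\beta\in K$, define its level as $\max_\beta(\deg a_\beta+w|\beta|)$. Let $\pi$ be a local parameter at $P_\infty$. If $Q$ has level at most $N$, its \emph{leading vector} at level $N$ is the value of $(\pi^{N-w|\beta|}a_\beta)_\beta$ at $P_\infty$. At any level, the leading vectors of an $r$-dimensional $K$-subspace form an $r$-dimensional $\F$-space. The reason is that the rescaled coefficient vectors form a saturated submodule, hence a direct summand, of a free module over the local ring at $P_\infty$. On $W_N(z)$ the leading-vector map has kernel $W_{N-1}(z)$, which proves the first inequality.

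For the second, take a basis $Q_1,\dots,Q_r\in W_N(z)$ of $U_N(z)$, and any $Q=\sum_j b_jQ_j$ of level at most $N'$ with $b_j\in K$. Cancelling leading terms repeatedly, we find $b_j'\in\cO$ with $\deg(b_j-b_j')<2g$. Then $\sum_j b_j'Q_j$ differs from $Q$ by a polynomial of level less than $N'$. It therefore lies in $W_{N'}(z)$ and has the same leading vector as $Q$ at level $N'$. This proves~\eqref{eq:slope}.

\emph{Step 2: finding a gap.} Put $\Delta=\lfloor\gamma n/(6M+4)\rfloor$, which exceeds both $2g$ and $mq$. Let $N_a=N_0+a\Delta$ for $0\le a\le6M+4$, and let
\[
s_z(a)=\big(\phi_z(N_{a+1})-\phi_z(N_a)\big)/\Delta\ \in[0,M].
\]
By~\eqref{eq:slope}, $s_z(a)\le r_z(N_{a+1})$ and $r_z(N_{a+2})\le s_z(a+3)$. By telescoping, some $a\in\{0,3,\dots,6M\}$ has $s_z(a+3)-s_z(a)<1/2$. Take the first such $a$ and define $N(z)=N_{a+1}$.

Call a word $v$ \emph{close} if $|\phi_v(N_b)-\phi_z(N_b)|\le\Delta/8$ for all $0\le b\le 6M+4$. A close word has $|s_v-s_z|\le1/4$, so $r_v(N_{a+2})-r_v(N_{a+1})<1$. Thus $U_{N_{a+2}}(v)=U_{N_{a+1}}(v)$.

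Suppose two close words $v,v'$ differ only at coordinate $i$. Multiplication by $(x-x(P_i))^m$ maps $W_{N_{a+1}}(v)$ into $W_{N_{a+2}}(v')$. Hence
\[
U_{N_{a+1}}(v)\subseteq U_{N_{a+2}}(v')=U_{N_{a+1}}(v'),
\]
and by symmetry equality holds. It now suffices to show that all the hybrids $v^i=(z_1',\dots,z_i',z_{i+1},\dots,z_n)$ are close.

\emph{Step 3: the hybrids are close.} Fix $N$ and all coordinates of $v$ except the $i$th. On the solution space of the other conditions, coordinate $i$ imposes at most $C_1=L'C_0$ equations, with coefficients of degree at most $D$ in $v_i$. So $\phi_v(N)$ varies by at most $C_1$ as $v_i$ varies. It is also constant away from the at most $C_1D$ roots of a nonzero minor of maximal size.

Replacing $z_i$ by $z_i'$ therefore changes $\E\phi_v(N)$ by at most $C_1^2D\eta$, or by at most $C_1$ at an exceptional index. The means for all hybrids lie within $(C_1^2D+C_1)\eta n$ of one another, which is at most $\Delta/24$ for small $\eta$. Each hybrid has independent coordinates. By McDiarmid's inequality, each $\phi_{v^i}(N_b)$ is within $\Delta/24$ of its mean except with probability $e^{-\Omega(n)}$. Since $v^0=z$, a union bound over $i$ and $b$ completes the proof.
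\end{proof}

\subsection{Solving for the Translation}

The next lemma is an instance of the standard orbit algorithm for unitriangular actions.

\begin{lemma}\label{lem:orbit}
Suppose we are given $O(1)$ triples $(h,U,U')$, where $h\in\F[x]$ has degree at most $d$ in $x$, and $U,U'$ are $K$-spans of given subspaces of $V_N$ with $N=O(n)$. The set of $f\in\cL_{t'}$ satisfying $\Sh_{hf}U=U'$ for every triple is either empty or a coset of the additive group
\[
\Gamma=\{u\in\cL_{t'}:\Sh_{hu}U=U\text{ for every triple}\}.
\]
It can be computed, as an affine space over $\F_p$, in polynomial time.
\end{lemma}

\begin{proof}
We may assume $\dim U=\dim U'$ in each triple. Shifts are unitriangular on monomials ordered by degree, and hence on exterior powers. Order the coordinates so that a shift adds to each coordinate a combination of earlier ones. Represent each subspace by the wedge product of a basis, scaled so that its first nonzero coordinate is $1$. Shifts preserve this scaling. After concatenating over the triples, we must solve $f\cdot\xi=\xi'$ for a unitriangular action of the additive group $\cL_{t'}$ on $K^{O(1)}$.

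Suppose the solutions for the first $b-1$ coordinates form $f_0+\Gamma_0$, where $\Gamma_0$ is the group preserving those coordinates of $\xi$. For $u\in\Gamma_0$, put $\Xi(u)=(u\cdot\xi-\xi)_b$. The vector $u\cdot\xi-\xi$ is zero before position $b$, so
\[
((f+u)\cdot\xi)_b=(f\cdot\xi)_b+\Xi(u)\qquad\text{for every }f .
\]
Thus $\Xi$ is additive on $\Gamma_0$, and matching coordinate $b$ is an $\F_p$-linear problem. There are $O(1)$ stages. After clearing denominators, each involves only elements of $\cL_{O(n)}$.
\end{proof}

All linear systems in this appendix have size $O(n\log q)$, so the exponents in the running times are absolute.

\section{Counting Agreement Patterns}

Fix an integer $\sigma$, depending only on $\eps$, such that
\[
\kappa=\frac2\sigma\ln(4\sigma)\le\frac{\eps^2}4 .
\]
Given constants $d$ and $D$, choose $\Lambda\subseteq\F\setminus\{0\}$ of size $4(d+1)+D$. Our multipliers come from the constant-size set
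\[
\cG=\Big\{\textstyle\sum_{b=0}^d\lambda_bx^b:\ \lambda_b\in\Lambda\Big\}.
\]
Each $h\in\cG$ vanishes at no more than $dq$ evaluation points. Its jet $\sum_b\lambda_b(x+Z)^b$ is an invertible $K$-linear function of $(\lambda_0,\dots,\lambda_d)$.

\begin{lemma}[Few patterns]\label{lem:patterns}
Let $\cS\subseteq\cL_{t'}$. Suppose that for each $h\in\cG^\sigma$, some nonzero $Q_h\in K[Y_0,\dots,Y_d]$ of total degree at most $D$ vanishes on the jets of the sumset $h_1\cS+\dots+h_\sigma\cS$. Then for every $z\in\F^n$, there are at most $n^{O(1)}e^{\kappa n}$ distinct sets $\{i:f(P_i)=z_i\}$ with $f\in\cS$.
\end{lemma}

It is essential that $\kappa$ does not depend on $d$, $D$ or $p$.

\begin{proof}
The hypothesis passes to subsets, so we keep one function for each agreement set and bound $|\cS|$. Polynomials are evaluated at functions through their jets.

\emph{Step 1: refinement.} If some polynomial of degree at most $D$ vanishes on more than a $1/(4\sigma)$ fraction of $\cS$ but not on all of it, replace $\cS$ by its zeros in $\cS$. This enlarges the $K$-space $\cI$ of polynomials of degree at most $D$ that vanish on $\cS$. The process therefore stops after $O(1)$ rounds, having lost only a constant factor in $|\cS|$.

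Now take each $Q_h$ of least degree for the refined set. Its partial derivatives cannot all be zero polynomials. Otherwise, since $K=\bigoplus_{b<p}x^bK^p$, we could write $Q_h=\sum_{b<p}x^bQ_{h,b}^{\,p}$, and each $Q_{h,b}$ would vanish on the sumset and have smaller degree. By minimality, some partial derivative of $Q_h$ is then nonzero at some point $\sum_ah_af_a$ of the sumset. Replace $f_1,\dots,f_\sigma$, one at a time, by independent uniform elements of $\cS$. By the refinement, each replacement makes this derivative vanish with probability at most $1/(4\sigma)$. Hence, for every $h$,
\begin{equation}\label{eq:grad}
\Pr_{f_1,\dots,f_\sigma\in\cS}\Big[\nabla Q_h\big(\jet\textstyle\sum_ah_af_a\big)\ne0\Big]\ge\frac34 .
\end{equation}

\emph{Step 2: many tangent spaces are small.} For $f\in\cS$, let $\Theta_f\subseteq K[Z]/(Z^{d+1})$ be the common kernel of the linear forms $\nabla Q(\jet f)$, $Q\in\cI$. Call $f$ \emph{thin} if, for some $j\le d$, the image of $\Theta_f$ modulo $Z^{j+1}$ has dimension less than $(j+1)/\sigma$. We claim that at least a $1/(4\sigma)$ fraction of $\cS$ is thin.

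Suppose that none of $f_1,\dots,f_\sigma$ is thin. Work over $\overline K$, and let $H_1,\dots,H_\sigma$ range over $\overline K[Z]/(Z^{d+1})$. The \emph{order} of a nonzero linear form $\lambda$ is the largest $j$ with $\lambda(Z^j)\ne0$. If $\lambda$ has order $j$, the pairing $(H,v)\mapsto\lambda(Hv)$ is nondegenerate modulo $Z^{j+1}$. Requiring $\lambda$ to annihilate every $H_a\Theta_{f_a}$ thus imposes at least $j+1$ independent linear conditions on $(H_1,\dots,H_\sigma)$. Up to scaling, the forms of order $j$ make up a variety of dimension $j$. It follows that $\sum_aH_a\Theta_{f_a}$ is the whole space for generic $H_a$.

This is witnessed by a nonzero minor of degree $d+1$ in the coefficients of the $H_a$. By the Schwartz--Zippel lemma,
\begin{equation}\label{eq:span}
\sum_a(\jet h_a)\,\Theta_{f_a}=K[Z]/(Z^{d+1})
\end{equation}
for at least three quarters of all $h\in\cG^\sigma$.

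If the claim were false, a random tuple would have no thin member with probability at least $3/4$. Some $h$ and $f_1,\dots,f_\sigma$ would then satisfy both~\eqref{eq:span} and the event in~\eqref{eq:grad}. However, fixing all summands but the $a$th turns $Q_h$ into an element of $\cI$. By the chain rule, the gradient in~\eqref{eq:grad} annihilates each $(\jet h_a)\Theta_{f_a}$. This contradiction proves the claim, and it remains to count thin functions.

\emph{Step 3: few Taylor coefficients are free.} For thin $f$, let $O_f\ne\emptyset$ be the set of orders of the nonzero forms $\nabla Q(\jet f)$, $Q\in\cI$. The image of $\Theta_f$ modulo $Z^{j+1}$ has dimension $j+1-|O_f\cap[0,j]|$. Define
\[
\cE_f=\Big\{i\in\N:\ \tbinom ij\equiv0\pmod p\ \text{ for all }j\in O_f\Big\}.
\]
This set is disjoint from $O_f$, so it has density less than $1/\sigma$ in some interval $[0,j]$ with $j\le d$.

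Let $\Pi$ be the least power of $p$ exceeding $d$. By Lucas's theorem, $\cE_f$ has period $\Pi$ and is closed under lowering base-$p$ digits. The interval $[0,j]$ is also closed under lowering digits. The digits of a uniform element of $[0,\Pi)$ are independent, so by Harris's inequality these two decreasing events are positively correlated. Hence $\cE_f$ has density less than $1/\sigma$ in a period. A period also contains at most $d^2$ elements of $\cE_f$: if $p\le d$ then $\Pi\le d^2$, and if $p>d$ then $\cE_f\cap[0,p)=[0,\min O_f)$. Therefore
\begin{equation}\label{eq:free}
|\cE_f\cap[0,t']|\le(t'+1)/\sigma+d^2\le n/\sigma .
\end{equation}

For each $j\in O_f$, choose $Q_j\in\cI$ whose gradient at $\jet f$ has order $j$. Membership in $\cI$ and the vanishing of the higher entries of this gradient are linear conditions in $O(1)$ unknowns, with coefficients in $\cL_{O(n)}$. By Cramer's rule, we may take the coefficients of $Q_j$ in $\cL_{O(n)}$. The nonzero functions $(\partial Q_j/\partial Y_j)(\jet f)$ then have $O(n)$ zeros in total. By the Hasse--Weil bound, the curve has at least $q^6-2gq^3\ge n^2/2$ affine points over $\F_{q^6}$. Choose such a point $P_f$ that avoids all these zeros.

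Group the thin functions by $P_f$ and by their Taylor coefficients of orders $0,\dots,2d$ at $P_f$. There are $n^{O(1)}$ classes. Fix one class and one member $f$. Every member has the form $f+u$, with expansion $u=\sum_{i>2d}u_iT^i$ at $P_f$. Give $u_i$ the weight $i-2d$.

Let $i>2d$ with $i\notin\cE_f$, and choose $j\in O_f$ with $\binom ij\ne0$ in $\F$. Expand the identity $Q_j(\jet f+\jet u)=0$ in $u$, and take the coefficient of $T^{i-j}$. There is no constant term. The linear part is a nonzero multiple of $u_i$ plus a combination of earlier coefficients. A term $u_{i_1}\cdots u_{i_r}$ with $r\ge2$ has $\sum_l(i_l-d)\le i$. Its weight is thus at most $i-2d$, and it involves only earlier coefficients.

By induction, each $u_i$ is a fixed polynomial, of weighted degree at most $i-2d$, in the \emph{free} coefficients, namely those with index in $\cE_f$. A function in $\cL_{t'}\otimes\F_{q^6}$ is linearly determined by its Taylor coefficients up to order $t'$. Hence, on this class, each $(f+u)(P_i)-z_i$ is a polynomial $G_i$ of weighted degree at most $n$ in $v$ free coefficients. By~\eqref{eq:free}, $v\le n/\sigma$.

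\emph{Step 4: counting.} If $v=0$, the class has one member. Otherwise we follow~\cite{rbg}, and attach to each member the product of those $G_i$ that are nonzero at it. This product is nonzero at another member only if the disagreement set of the latter contains that of the former. Since the disagreement sets are distinct, the products are linearly independent. They have weighted degree at most $n^2$, and the weights of the variables are distinct positive integers. The size of the class is therefore at most
\[
\Big|\Big\{c\in\N^v:\sum_{j=1}^vjc_j\le n^2\Big\}\Big|\le\frac{\big(n^2+v(v+1)/2\big)^v}{(v!)^2}\le\Big(\frac{4n}v\Big)^{2v}\le(4\sigma)^{2n/\sigma}=e^{\kappa n}.\qedhere
\]
\end{proof}

\section{The Decoder}

\begin{proof}[Proof of Theorem~\ref{thm:decode}]
Write the received word as $f+e$ with $f\in\cL_{t'}$. Products of words are taken coordinatewise. Each probabilistic assertion below fails with probability $e^{-\Omega(n)}$, and there are $O(1)$ of them.

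\emph{Part (a).} Take $L'=1$ and $A_i'=\{0\}$. The decoder draws its own noise sample $z$, and computes $N=N(z)$ and $U=U_N(z)\ne0$. The word $z$ has at least $t'+\eps n/2$ zeros, so the root property gives $Q(0)=0$ for every $Q\in U$.

For $h\in\cG$, the words $he$ and $z$ have the same law at all but $dq$ coordinates. Lemma~\ref{lem:rigid} and~\eqref{eq:cov} give $U_N(h(f+e))=\Sh_{hf}U$. Applying Lemma~\ref{lem:orbit} to all $h\in\cG$, the decoder obtains $f+\Gamma$.

Suppose $0\ne u\in\Gamma$, and take $0\ne Q\in U$. Then $Q(\jet(hu))=(\Sh_{-hu}Q)(0)=0$ for all $h\in\cG$. But $\jet u$ is a unit, so $Q(\jet h\cdot\jet u)$ is a nonzero polynomial of degree at most $D<|\Lambda|$ in the coefficients of $h$. It cannot vanish on all of $\Lambda^{d+1}$. Hence $\Gamma=0$.

\emph{Part (b).} Take $L'=L^\sigma$, and take $\eta$ from Lemma~\ref{lem:rigid}. We may take $A_i=\{0\}\cup\{u:\mu_i(u)>\eta\}$. Let $\alpha_i$ be $\mu_i$ conditioned on $A_i$, and let $\alpha=\prod_i\alpha_i$. For each $h\in\cG^\sigma$, use the sets $A_i'=\sum_ah_a(P_i)A_i$. The decoder forms the words
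\[
z^h=h_1e^0+\sum_{b\ne1}h_bu^b,\qquad z^{h,a}=h_a(f+e)+\sum_{b\ne a}h_bu^b\quad(1\le a\le\sigma),
\]
where $e^0\sim\mu$ and $u^b\sim\alpha$ are drawn afresh for each word. It computes $N_h=N(z^h)$ and $U^h=U_{N_h}(z^h)\ne0$. We have $z_i^h\in A_i'$ whenever $e_i^0=0$, which happens at least $t'+\eps n/2$ times. The root property gives $Q(0)=0$ for all $Q\in U^h$.

Compare the laws of $z^h$ and $z^{h,a}-h_af$ at a coordinate $i$ with $h_1(P_i)h_a(P_i)\ne0$. This excludes at most $2dq$ coordinates. The events $e_i^0\in A_i$ and $e_i\in A_i$ contribute the same measure to the two laws. The complementary events contribute measures whose atoms are at most $\eta$. So the laws differ by at most $\eta$ at every point, and Lemma~\ref{lem:rigid} gives
\[
U_{N_h}(z^{h,a})=\Sh_{h_af}U^h\qquad\text{for all }h\text{ and }a .
\]
By~\eqref{eq:cov}, this event does not depend on $f$. Lemma~\ref{lem:orbit} now yields $f+\Gamma$, where
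\[
\Gamma=\{u\in\cL_{t'}:\Sh_{h_au}U^h=U^h\text{ for all }h\text{ and }a\}.
\]
The shifts preserving $U^h$ form a group, and this group contains $h_1\Gamma+\dots+h_\sigma\Gamma$. Every $Q\in U^h$ therefore vanishes on the jets of that sumset. By Lemma~\ref{lem:patterns}, the words of $\Gamma$ have at most $n^{O(1)}e^{\eps^2n/4}$ distinct supports.

Each nonempty support has size at least $n-t'\ge\eps n$. The set $J$ is independent of $\Gamma$, and it misses such a support with probability at most $e^{-\eps^2n}$. By a union bound, no nonzero element of $\Gamma$ vanishes on $J$. Thus, if $f$ vanishes on $J$, it is the only element of $f+\Gamma$ that does, and linear algebra over $\F_p$ finds it.
\end{proof}

\section{The Quantum Algorithm}

\subsection{Syndrome Collisions}

Call distinct words $e,e'$ of weight at most $\ell$ \emph{partners} if $e-e'\in\cC_{t'}$. Define
\[
X_J(\mu,\ell)=\sum_{\substack{e,e'\text{ partners}\\ e-e'\in\cD_J}}\sqrt{\mu(e)\mu(e')} .
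\]

\begin{lemma}\label{lem:collide}
For every $L$ there is $\eta>0$ such that the following holds. If $\mu$ is $(L,\eta)$-split, $t'+\ell\le(1-\eps)n$, and $J$ is $\eps$-random, then $\E_JX_J(\mu,\ell)\le e^{-\Omega(n)}$.
\end{lemma}

\begin{proof}
Since $\ell<n-t'$, a partner of $e$ is determined by its support. So $e$ has at most $2^n$ partners. Choose $0<\zeta\le\eps/4$ whose binary entropy, in nats, is at most $\eps^2/4$. Put $b=\lceil\zeta n\rceil$ and $I(e)=\{i:e_i\notin A_i\}$. Call a pair of partners \emph{aligned} if both $I(e)\setminus I(e')$ and $I(e')\setminus I(e)$ have fewer than $b$ elements.

\emph{Pairs that are not aligned.} Let $\mathcal B$ be the set of $e$ having a partner $e'$ with $|I(e)\setminus I(e')|\ge b$. Specify a $b$-element subset $S$ of this difference, the support $S'$ of $e'$, and the values $e_i'\in A_i$ for $i\in S$. There are at most $4^nL^b$ choices.

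Fix these choices and the entries of $e$ outside $S$. The codeword $e-e'$ is then known outside $S\cup S'$, a set of fewer than $n-t'$ positions, so it is determined. This determines $e$ on $S$, where each entry lies outside $A_i$ and has probability at most $\eta$. Hence $\mu(\mathcal B)\le4^n(L\eta)^b$. By symmetry and the Cauchy--Schwarz inequality, the pairs that are not aligned contribute at most
\[
2\sqrt{2^n\mu(\mathcal B)}\,\sqrt{2^n}\le2\cdot4^n(L\eta)^{b/2}\le2^{1-n},
\]
provided $(L\eta)^{\zeta/2}\le1/8$.

\emph{Aligned pairs.} Fix $e$ and $S=I(e')\setminus I(e)$. There are at most $e^{\eps^2n/4}$ choices of $S$. Outside $I(e)\cup S$, the codeword $e-e'$ has its $i$th entry in $e_i-A_i$. Since $0\in A_i$, we have $|I(e)|\le\ell$, so there are at least $n-\ell-\zeta n\ge t'+\eps n/2$ such positions.

Let $\cS$ be the set of functions in $\cL_{t'}$ obeying these restrictions. At each of these positions, the sumset $\sum_ah_a\cS$ takes at most $L^\sigma$ values. Lemma~\ref{lem:interp} with $L'=L^\sigma$, together with the root property, supplies the polynomials $Q_h$ required by Lemma~\ref{lem:patterns}. That lemma, with $z=e$, bounds the number of supports of $e'$.

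Thus each $e$ has at most $n^{O(1)}e^{\eps^2n/2}$ aligned partners. Since $\sqrt{\mu(e)\mu(e')}\le(\mu(e)+\mu(e'))/2$, the same number bounds the sum over all aligned pairs. Each pair satisfies $e-e'\in\cD_J$ with probability at most $e^{-\eps^2n}$, which proves the lemma.
\end{proof}

\subsection{Performance on HOPI}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We choose $\eps$ small in terms of $\delta$, using the uniform continuity of $\Phi_\rho(\tau)$ on $[0,1]^2$. Instances with bounded $q$ are solved by exhaustive search. If $R\le3\eps$ or $\rho\in\{0,1\}$, a random constant function achieves $\rho$, which suffices. Otherwise put
\[
\tau=\min(R-3\eps,\,1-\rho),\qquad\ell=\lfloor(\tau+\eps)n\rfloor .
\]
Since $t'\le n-k+2g-1$, we have $t'+\ell+1\le(1-\eps)n$. Amplitudes, samples and gates are implemented to sufficiently high inverse-polynomial precision, at a total cost of $o(1)$.

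\emph{Step 1: making the noise split.} Let $\eta(L)$ be small enough for both Theorem~\ref{thm:decode}(b) and Lemma~\ref{lem:collide}. Define
\[
\eta_0=1,\qquad L_b=1+\lfloor1/\eta_b\rfloor,\qquad\eta_{b+1}=\tfrac12\min\big(\eta_b,\eta(L_b)\big).
\]
Let $a_i^\tau$ denote the Fourier coefficients of~\eqref{eq:local}. For a given $b$, let $\eps_i$ be the total squared mass of the coefficients with $u\ne0$ and $\eta_{b+1}<|a_i^\tau(u)|^2\le\eta_b$. These bands are disjoint, so we can choose $b<\lceil1/\eps\rceil$ with $\sum_i\eps_i\le\eps n$.

Set the coefficients in this band to zero, and raise the constant coefficient to $\sqrt{1-\tau+\eps_i}$. This gives unit vectors $\psi_i$, with coefficients $a_i$, such that $\|\psi_i-\psi_i^\tau\|^2\le2\eps_i$. Consequently,
\begin{equation}\label{eq:score}
\frac1n\sum_i\E_{z\in\F}\big[\mathbf 1_{F_i}(z)|\psi_i(z)|^2\big]\ge\Phi_\rho(\tau)-2\sqrt{2\eps}.
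\end{equation}
The noise $\mu_i=|a_i|^2$ is $(L_b,\eta(L_b)/2)$-split and has $\mu_i(0)\ge1-\tau$. Both parameters range over a finite set depending only on $\eps$.

For the analysis, let $\tilde\mu_i$ be the mixture of $\mu_i$ with weight $1-1/q$ and the uniform distribution with weight $1/q$. Then $\tilde\mu$ is $(L_b,\eta(L_b))$-split, and for every $i$ and $e$,
\begin{equation}\label{eq:dom}
\mu(e)\le\prod_{j\ne i}\mu_j(e_j)\le e^{o(n)}\tilde\mu(e).
\end{equation}

\emph{Step 2: the circuit.} Classically sample an $\eps$-random set $J$ and the coins of the decoder of Theorem~\ref{thm:decode}(b). Let the columns of $B$ be a basis of $\cD_J^\perp=\cC_t+\F^J$, where $\F^J$ denotes the words supported on $J$. To decode a syndrome $B^Te$, choose any word with that syndrome, run the decoder on it, and subtract the resulting codeword.

With probability $1-o(1)$, three things hold: $|J|\le2\eps n$, the syndrome decoder fails on a set of $\mu$-measure $o(1)$, and $X:=X_J(\tilde\mu,\ell+1)\le e^{-\Omega(n)}$. The last two follow from Markov's inequality. Assume all three.

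Prepare $\sum_ea(e)\ket e\ket{B^Te}$, and reversibly subtract the decoded error from the first register. The errors that have weight at most $\ell$ and are decoded correctly carry probability $1-o(1)$. The state is therefore within $o(1)$ of $\ket0\otimes\sum a(e)\ket{B^Te}$, where the sum runs over those errors. The same sum over the incorrectly decoded errors of weight at most $\ell$ has squared norm at most $o(1)+e^{o(n)}X=o(1)$, by~\eqref{eq:dom}. So the state is within $o(1)$ of
\[
\ket0\otimes\sum_{\wt e\le\ell}a(e)\ket{B^Te}.
\]
Apply the Fourier transform to the second register, measure it, and multiply the outcome by $B$. This gives a word $z\in\cC_t+\F^J$. Output a function $f\in\cL_t$ that agrees with $z$ outside $J$.

\emph{Step 3: the objective.} Let $\Psi(z)=\sum_{\wt e\le\ell}a(e)\chi(e\cdot z)$. Uniformly in $i$, the measured word satisfies
\[
\Pr[z_i\in F_i]=\E_{z\in\cD_J^\perp}\big[\mathbf 1_{F_i}(z_i)|\Psi(z)|^2\big]+o(1),
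\]
where the expectation is over a uniform word. Expand $\mathbf 1_{F_i}(z_i)\Psi(z)=\sum_ea'(e)\chi(e\cdot z)$. The coefficients $a'$ are supported on words of weight at most $\ell+1$. They satisfy $|a'(e)|^2\le\prod_{j\ne i}\mu_j(e_j)$, because the remaining factor is a Fourier coefficient of a function of $z_i$ of norm at most $1$. By orthogonality of characters, the expectation above equals
\[
\sum_{\substack{e-e'\in\cD_J\\ \wt e'\le\ell}}a'(e)\,\overline{a(e')} .
\]
By~\eqref{eq:dom}, the terms with $e\ne e'$ contribute at most $e^{o(n)}X=o(1)$ in absolute value. The terms with $e=e'$ give the average of $\mathbf 1_{F_i}(z_i)|\Psi(z)|^2$ over all of $\F^n$. On $\F^n$, the function $\Psi$ is within $o(1)$ of $\prod_j\psi_j(z_j)$ in mean square, so this average is $\E[\mathbf 1_{F_i}|\psi_i|^2]+o(1)$.

Combining this with~\eqref{eq:score} and giving up the constraints in $J$, we obtain
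\[
\frac{\langle s\rangle}n\ge\Phi_\rho(R-3\eps)-2\sqrt{2\eps}-2\eps-o(1)\ge\Phi_\rho(R)-\delta .
\]
State preparation, the Fourier transform and the reversible decoder each take time $C(\delta)\,n^c$ with $c$ absolute.
\end{proof}

\subsection{Reed--Solomon Codes}

\begin{proof}[Proof of Corollary~\ref{cor:rs}]
Take $\cO=\F[x]$, $K=\F(x)$, $g=0$ and $\deg x=1$. The quantities $dq$, $dq^2$ and $mq$ become $d$, $0$ and $m$. The dual code is the Reed--Solomon code with $t'=n-k-1$, up to nonzero scalings of its coordinates. Such scalings preserve supports and the split property. In Lemma~\ref{lem:patterns}, choose $P_f$ in the quadratic extension of $\F$, which has between $n^2$ and $n^{O(1)}$ elements. In the definition of $\tilde\mu$, use the mixing weight $n^{-1/3}$. All other steps are unchanged.
\end{proof}

\end{document}
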